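\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\pmb{C}}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\bm}{\mathbf m}
\newcommand{\pl}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title{Self-similar subsets of self-similar Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

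\begin{abstract}
Feng, Rao and Wang answered a question of Mattila by classifying the self-similar subsets of the middle-third Cantor set. We answer the question, up to similarity, for every self-similar set $E\subset\R$ with the strong separation condition: a self-similar set $F$ has a similar copy in $E$ if and only if some copy is produced by a finite transducer. No arithmetic assumption is made, and $F$ may have overlaps. It follows that, up to similarity, $E$ has only countably many self-similar subsets, all defined over the field of $E$, and that for algebraic data it is decidable whether $F$ embeds in $E$. If the ratios of $F$ are incommensurable, a single transducer accounts for all its copies.
\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

In 1998 Mattila \cite{Cso} asked which self-similar sets are contained in the middle-third Cantor set $\C$. Feng, Rao and Wang \cite{FRW} classified them through a study of addition in base $3$. Their method extends to most central Cantor sets of ratio less than $1/3$. For larger ratios it breaks down, because a difference of two points can have many expansions. Our aim is to answer Mattila's question, up to similarity, with $\C$ replaced by any strongly separated self-similar subset of the line.

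We first fix the terminology. An \emph{affine map} is a map $f(x)=a_fx+b_f$ of $\R$ with \emph{slope} $a_f\ne0$. Throughout the paper,
\[
\Phi=\{\phi_i(x)=\alpha_ix+e_i\}_i,\qquad \Psi=\{\psi_j(x)=\beta_jx+d_j\}_j
\]
are finite families of contracting affine maps, that is, iterated function systems (IFSs). Their attractors $E=\bigcup_i\phi_i(E)$ and $F=\bigcup_j\psi_j(F)$ are not singletons. We always assume that $\Phi$ satisfies the \emph{strong separation condition}: the sets $\phi_i(E)$ are pairwise disjoint. Nothing more is assumed about $\Psi$. For a word $u=i_1\ldots i_n$, possibly empty, write $\phi_u=\phi_{i_1}\circ\cdots\circ\phi_{i_n}$ and $\alpha_u=\alpha_{i_1}\cdots\alpha_{i_n}$. Define $\psi_v$ and $\beta_v$ in the same way. An \emph{embedding} is an affine map $f$ with $f(F)\subseteq E$.

The obvious self-similar subsets of $E$ are generated by compositions $\phi_u$. More are obtained by allowing a finite memory.

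\begin{de}
A \emph{transducer} from $\Psi$ to $\Phi$ is a finite non-empty set $S$ of affine maps such that for every $g\in S$ and every $j$ there are a word $u$ and a map $g'\in S$ with
\begin{equation}\label{e-trans}
g\circ\psi_j=\phi_u\circ g'.
\end{equation}
\end{de}

One may view $S$ as an automaton which, in state $g$, reads $j$, writes $u$ and moves to $g'$. Given an address of $x\in F$, it writes the address of $g(x)$ in $E$. Thus each $g\in S$ is an embedding (Lemma \ref{lem-easy}). Our main result is the converse.

\begin{thm}\label{thm-main}
There is an embedding of $F$ into $E$ if and only if there is a transducer from $\Psi$ to $\Phi$.
\end{thm}

Hence every self-similar subset of $E$ is obtained, up to similarity, by choosing a finite table of transitions and solving the equations \eqref{e-trans}.

\begin{ex}
Let $\phi_i(x)=(x+2i)/3$ and $\psi_j(x)=x/9+56j/81$ for $i,j\in\{0,1\}$, so that $E=\C$. The maps $g_s(x)=x+2s/9$, $s\in\{0,1\}$, satisfy $g_s\circ\psi_j=\phi_{js}\circ g_j$. They form a transducer which remembers the last letter read. So $F\subset\C$, although $\psi_1$ is not of the form $\phi_u$.
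\end{ex}

The states of a transducer send the fixed point of $\psi_j$ to points with eventually periodic addresses. On the other hand, $\C$ contains uncountably many translates of the attractor of $\{x/9,(x+2)/9\}$ \cite{FW,FRW}. So an embedding need not belong to a transducer. This can happen only if the ratios of $\Psi$ are commensurable.

\begin{thm}\label{thm-nonlattice}
Suppose that $\log|\beta_j|/\log|\beta_{j'}|\notin\Q$ for some $j,j'$, and that $F$ embeds in $E$. Then there is a transducer $S$ such that the embeddings of $F$ into $E$ are exactly the maps $\phi_u\circ g$ with $g\in S$.
\end{thm}

For $F=E$, a finiteness theorem of this kind is due to Elekes, Keleti and M\'ath\'e \cite[Section 4]{EKM}. Theorem \ref{thm-main} has the following consequences.

\begin{cor}\label{cor-arith}
Let $K$ be the field generated by the coefficients of $\Phi$. If $F$ embeds in $E$, then there is an embedding $g$ for which the following hold.
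\begin{itemize}
\item[(i)] The maps $g\psi_jg^{-1}$ have coefficients in $K$. In particular, $E$ has only countably many self-similar subsets up to similarity.
\item[(ii)] The group generated by the maps $g\psi_jg^{-1}$ has a subgroup of finite index which lies in the group generated by $\Phi$.
\item[(iii)] For each $j$ there are rationals $t_{ij}\ge0$ with $|\beta_j|=\prod_i|\alpha_i|^{t_{ij}}$.
\end{itemize}
\end{cor}

\begin{cor}\label{cor-dec}
There is an algorithm which, given $\Phi$ and $\Psi$ as above with algebraic coefficients, decides whether $F$ embeds in $E$.
\end{cor}

Earlier work on general pairs $E,F$ concerns property (iii), which was conjectured by Feng, Huang and Rao \cite[Conjecture 1.2]{FHR} for totally disconnected sets. For homogeneous $\Phi$ it follows from the solutions of Furstenberg's intersection conjecture by Shmerkin \cite{Shm} and Wu \cite{Wu}. For non-homogeneous $\Phi$, commensurability was obtained by Feng and Xiong \cite{FX} when $\dim_HE$ is small, and by Algom, Hochman and Wu \cite{AHW} under a Diophantine condition which covers algebraic ratios. Shmerkin and Usuki \cite{SU} proved sharp intersection bounds under a condition of the same type. These results restrict the ratios. They do not restrict the translation parts, and they give no criterion for an embedding to exist.

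Finally we return to the central Cantor sets. For $0<\alpha<1/2$, let $\C_\alpha$ be the attractor of $\{\alpha x,\alpha x+1\}$. By Corollary \ref{cor-arith}, the ratios of its non-trivial self-similar subsets have the form $\pm\alpha^{q/p}$ with $p,q$ coprime. Following \cite{FRW}, let $\Lambda_p$ be the set of $\alpha$ for which the denominator $p$ occurs.

\begin{thm}\label{thm-central}
Let $0<\alpha<1/2$ and $p\ge2$. Then $\alpha\in\Lambda_p$ if and only if there are non-zero polynomials $P_0,\dots,P_{p-1}$ with coefficients in $\{0,\pm1\}$ such that
\begin{equation}\label{e-poly}
P_i(\alpha)=\alpha^{i/p}P_0(\alpha),\qquad 0\le i<p.
\end{equation}
In that case $\alpha$ is an algebraic unit. For all other $\alpha$, the non-trivial self-similar subsets of $\C_\alpha$ have only ratios $\pm\alpha^m$ with $m$ an integer.
\end{thm}

For $1/4<\alpha<1/3$ this criterion is in \cite[Section 7]{FRW}. The authors ask there whether $\Lambda_p$ meets $(1/4,1/3)$ for some $p\geq3$. It does.

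\begin{ex}
Let $\alpha\approx0.3177$ solve $\alpha=(1-\alpha)^3$. Then \eqref{e-poly} holds with $p=3$ for $P_0=1+x$, $P_1=1-x^2$ and $P_2=1-x-x^2+x^3$.
\end{ex}

The proof of Theorem \ref{thm-main} uses the renormalization of embeddings, as in \cite{FHR,FX,AHW}. Its new ingredient is a sumset inequality with no loss in the number of scales. This inequality forces the renormalized copies of $F$ to satisfy many \emph{exact} relations. Exact relations survive when the coefficients are specialized or conjugated, so Diophantine tools become available even for transcendental data.

Here is the plan. Section \ref{S-2} sets up the renormalization, and Section \ref{S-3} contains two additive estimates. In Section \ref{S-4} we derive a rigidity principle for minimal sets of embeddings, and in Section \ref{S-5} we show that such a set has finitely many slopes. Theorems \ref{thm-nonlattice} and \ref{thm-main} are proved in Sections \ref{S-6} and \ref{S-7}, and the remaining statements in Section \ref{S-8}. The results quoted from number theory and projection theory are stated in Appendix \ref{S-A}.

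\section{Renormalization of embeddings}\label{S-2}

After conjugating $\Psi$ by a translation, we assume that $\psi_1(0)=0$. Thus $0\in F$. Fix a word $w=11\ldots1$ of even length with $\lambda:=\beta_w<\min_j|\beta_j|$, and put
\[
\V_n=\{v:\ \lambda^{n+1}<|\beta_v|\le\lambda^n\}.
\]
Every word $v$ with $|\beta_v|>\lambda^{n+1}$ can be continued to a word in $\V_n$. The set $F$ has positive dimension and is covered by the sets $\psi_v(F)$, $v\in\V_n$. So there is $\eps_0>0$ with
\begin{equation}\label{e-many}
\#\{\psi_v(0):v\in\V_n\}\ge e^{\eps_0n}\quad\text{for all large }n.
\end{equation}
The letters $c,C$ denote positive constants which depend only on the data fixed at the time. They may change from line to line.

Let $\Delta$ be the least distance between two of the sets $\phi_i(E)$. Then
\begin{equation}\label{e-gap}
\dist\big(\phi_{ui}(E),\,E\setminus\phi_{ui}(E)\big)\ge\Delta|\alpha_u|.
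\end{equation}
An embedding $f$ is \emph{reduced} if $f(F)$ meets at least two of the sets $\phi_i(E)$. Let $\E$ be the set of reduced embeddings. Every embedding is uniquely of the form $\phi_u\circ f$ with $f\in\E$. Hence for $f\in\E$ and a word $v$ there is a unique word $u=u(f,v)$ such that
\[
f\cdot v:=\phi_u^{-1}\circ f\circ\psi_v\in\E .
\]
Define the \emph{displacement} $\delta(f,v)=a_f\psi_v(0)-\phi_u(0)$, and put $\eta(f,v)=\delta(f,v)/a_f$. Then
\begin{equation}\label{e-coord}
a_{f\cdot v}=\frac{a_f\beta_v}{\alpha_u},\qquad
b_{f\cdot v}=\frac{b_f+\delta(f,v)}{\alpha_u},\qquad
\frac{b_{f\cdot v}}{a_{f\cdot v}}=\frac{b_f/a_f+\eta(f,v)}{\beta_v}.
\end{equation}

\begin{lem}\label{lem-basic}
\begin{itemize}
\item[(i)] $\E$ is compact, and $c\le|a_f|\le C$ on $\E$. Hence $c|\beta_v|\le|\alpha_{u(f,v)}|\le C|\beta_v|$.
\item[(ii)] We have $u(f,vv')=u(f,v)\,u(f\cdot v,v')$ and $f\cdot(vv')=(f\cdot v)\cdot v'$. Moreover,
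\begin{equation}\label{e-cocycle}
\eta(f,vv')=\eta(f,v)+\beta_v\,\eta(f\cdot v,v').
\end{equation}
\item[(iii)] If $f,f'\in\E$ and $\sup_F|f-f'|\le c|\beta_v|$, then $u(f',v)=u(f,v)$.
\end{itemize}
\end{lem}
\begin{proof}
For $f\in\E$ we have $\Delta\le|a_f|\diam F\le\diam E$ and $b_f\in E$. The conditions defining $\E$ pass to limits, which gives (i). Part (ii) follows from the uniqueness of $u$ and a direct computation. For (iii), let $u=u(f,v)$ and $x\in\psi_v(F)$. By (i) and \eqref{e-gap}, $f'(x)$ lies in the same set $\phi_{ui}(E)$ as $f(x)$. Hence $\phi_u^{-1}f'\psi_v$ is a reduced embedding.
\end{proof}

In particular $f\mapsto f\cdot v$ is continuous and locally injective. A set $M\subseteq\E$ is \emph{invariant} if $f\cdot v\in M$ for all $f\in M$ and all $v$. It is \emph{minimal} if it is minimal among the non-empty closed invariant sets. Every non-empty closed invariant set contains a minimal one, and all orbits in a minimal set are dense. We write
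\[
M_a=\{b_f:\ f\in M,\ a_f=a\}\subseteq E .
\]

The easy half of Theorem \ref{thm-main} is the following.

\begin{lem}\label{lem-easy}
Every member of a transducer is an embedding.
\end{lem}
\begin{proof}
Iterating \eqref{e-trans} gives $g\psi_v=\phi_ug'$ with $g'\in S$. As $S$ is finite, $|\alpha_u|\le C|\beta_v|$. So $g(\psi_v(0))=\phi_u(g'(0))$ is within $C|\beta_v|$ of $E$. Now let $v$ run through the prefixes of an address of a point of $F$.
\end{proof}

\section{Sums and differences in uniformly disconnected sets}\label{S-3}

We use the maximum norm on $\R^r$. An \emph{$s$-chain} is a finite sequence whose consecutive terms are at distance at most $s$. A set is \emph{$L$-disconnected} if, for every $s>0$, all its $s$-chains have diameter at most $Ls$. We always take $L\ge2$. The set $E$ has this property for some $L$: apply \eqref{e-gap} to the smallest set $\phi_u(E)$ containing a given chain.

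Let $N(X,\rho)$ be the number of half-open cubes of the grid $\rho\Z^r$ which meet $X$. A set is \emph{$\rho$-separated} if its points have mutual distances at least $\rho$. This section proves two estimates.

\begin{pro}\label{pro-sum}
For every $L$ there is $c_1\in(0,1)$ with the following property. If $A,B\subset\R$ are non-empty and bounded, and $A+B$ is $L$-disconnected, then
\[
2N(A+B,\rho)\ge N(A,\rho)^{c_1}N(B,\rho)\quad\text{for all }\rho>0 .
\]
\end{pro}

\begin{pro}\label{pro-diff}
Let $X\subseteq X'\subset\R^r$ be non-empty and bounded, with $X$ $L$-disconnected. For every $\theta>0$ there is $\gamma>0$ such that the following holds for all small $\rho$. A $\rho$-separated set of vectors $y$ satisfying
\[
N\big(X\cap(X'+y),\rho\big)\ge\rho^\gamma N(X',\rho)
\]
has at most $\rho^{-\theta}$ elements.
\end{pro}

Proposition \ref{pro-diff} is of the kind given by the inverse theorems of Hochman \cite{Hoc} and Shmerkin \cite{Shm}; we include a direct proof. In Proposition \ref{pro-sum} it is essential that $N(A,\rho)$ need not be a power of $1/\rho$. Related inequalities for subsets of discrete cubes are in \cite{GMRSZ,BIKM}.

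Proposition \ref{pro-sum} rests on two lemmas. Define a \emph{tree} recursively: it is a single point, or a union of two disjoint trees whose distance is at least $2L$ times the diameter of each. The first lemma follows an idea from metric Ramsey theory \cite{BLMN}.

\begin{lem}\label{lem-ramsey}
There is $k=k(L)$ such that every finite non-empty $L$-disconnected set $A\subset\R$ contains a tree with at least $|A|^{1/k}$ points.
\end{lem}
\begin{proof}
Put $\tau=1-1/L$ and choose $k$ with $2L^2\tau^k\le1$. We construct trees $A^{(0)},\dots,A^{(k-1)}\subseteq A$ with
\[
\diam A^{(j)}\le\tau^j\diam A,\qquad \prod_j|A^{(j)}|\ge|A| .
\]
If $|A|=1$, take $A^{(j)}=A$. Otherwise cut $A$ into $A_1,A_2$ at a largest gap, of length $t$. Then $\diam A\le Lt$, so $\diam A_i\le\tau\diam A$. Use induction on $|A|$. For $j\ge1$, let $A^{(j)}$ be the larger of $A_1^{(j-1)}$ and $A_2^{(j-1)}$. Let $A^{(0)}=A_1^{(k-1)}\cup A_2^{(k-1)}$. This is a tree, since its two parts have diameter at most $\tau^kLt\le t/(2L)$. Finally,
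\[
\prod_j|A^{(j)}|\ge\prod_j|A_1^{(j)}|+\prod_j|A_2^{(j)}|\ge|A|.\qedhere
\]
\end{proof}

\begin{lem}\label{lem-tree}
Let $J=\lceil3L\rceil+2$ and $\omega=2^{-J}$. If $A\subset\R$ is a tree, $B$ is finite and $A+B$ is $L$-disconnected, then $|A+B|\ge|A|^\omega|B|$.
\end{lem}
\begin{proof}
We use induction on $|A|$, the case $|A|=1$ being trivial. Let $A_1,A_2$ be the two parts of $A$, with sizes $n_1\ge n_2$, and put $\mu_i=n_i^\omega$. Choose $a_i\in A_i$ with $|a_2-a_1|=t:=\dist(A_1,A_2)$. Call two points of $A+B$ equivalent if they are joined by a $t/(2L)$-chain in $A+B$. The classes have diameter at most $t/2$. For $b\in B$, the set $A_i+b$ lies in a single class $Q_i(b)$.

Draw an arrow from $Q_1(b)$ to $Q_2(b)$ for each $b\in B$. Suppose the arrows of $b_1,\dots,b_p$ form a directed path. Then $b_{i+1}-b_i$ is within $t/2$ of $a_2-a_1$. So the points $a_1+b_i$ form a $3t/2$-chain of diameter at least $(p-1)t/2$, whence $p\le J-1$. Let $d(Q)\le J-1$ be the greatest length of a directed path starting at $Q$. Put
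\[
z=\mu_2/(2\mu_1),\qquad \chi(Q)=z^{d(Q)}\in[z^{J-1},1].
\]
Then $\chi(Q_1(b))\le z\chi(Q_2(b))$ for all $b$.

By induction, $|Q|\ge\mu_i\,\#\{b:Q_i(b)=Q\}$ for $i=1,2$. Average these two bounds with weights $1-\chi(Q)$ and $\chi(Q)$, and sum over $Q$. This gives
\[
|A+B|\ge\sum_{b\in B}\big(\mu_1-\mu_1\chi(Q_1(b))+\mu_2\chi(Q_2(b))\big)\ge|B|\,\mu_1(1+z^J).
\]
Since $\omega J\le1$, we have $1+z^J\ge1+\omega n_2/n_1\ge(1+n_2/n_1)^\omega$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-sum}]
Let $A_1=\{\lfloor a/\rho\rfloor:a\in A\}$ and $B_1=\{\lfloor b/\rho\rfloor:b\in B\}$. Then $|A_1+B_1|\le2N(A+B,\rho)$. Every point of $\rho(A_1+B_1)$ is within $2\rho$ of $A+B$. As $A_1+B_1\subset\Z$, it follows that $A_1+B_1$ is $9L$-disconnected, and so is $A_1$. Apply the two lemmas with $9L$ in place of $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-diff}]
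Suppose that $Y$ is such a set and $|Y|>\rho^{-\theta}$. It lies in a fixed bounded cube.

\emph{Step 1.} A \emph{full tree} of depth $0$ is a point. A full tree of depth $q$ is a union of two full trees $Y_0,Y_1$ of depth $q-1$ with
\[
\dist(Y_0,Y_1)\ge8\max\{\diam Y_0,\diam Y_1,\rho\}.
\]
Fix an integer $G$ with $G^{\theta/2}\ge19^r+1$. Let $n(i,q)$ be the largest size of a $\rho$-separated subset of a half-open cube of side $G^i\rho$ which contains no full tree of depth $q$. Then $n(i,0)=0$ and $n(0,q)\le1$. Divide the cube into $G^r$ equal subcubes. At most $19^r$ of them can contain a full tree of depth $q-1$ from the set. Hence
\[
n(i,q)\le19^rn(i-1,q)+G^rn(i-1,q-1),
\]
and by induction $n(i,q)\le G^{i\theta/2+rq}$. So for small $\rho$, the set $Y$ contains a full tree $Y'$ of depth $q\ge c\log(1/\rho)$, where $c$ does not depend on $\gamma$. Label its points by their addresses $(y_1,\dots,y_q)\in\{0,1\}^q$.

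\emph{Step 2.} Let $m=\lceil\rho^\gamma N(X',\rho)\rceil$. For each $y\in Y'$ choose $m$ points $x\in X\cap(X'+y)$ in distinct grid cubes. Give the resulting $2^qm$ pairs $(x,y)$ the uniform probability $\mathbb P$. Let $Q$ and $Q'$ be the grid cubes containing $x$ and $x-y$. The Shannon entropies satisfy
\[
H(y,Q)=\log(2^qm),\qquad H(y,Q')\ge\log(2^qm)-r\log2,
\]
while $H(Q)$ and $H(Q')$ are at most $\log N(X',\rho)$. Therefore
\[
H(y\mid Q)+H(y\mid Q')\ge2q\log2-q\eps^2,\qquad \eps^2:=\frac{2\gamma\log(1/\rho)+r\log2}{q}.
\]
By the chain rule there is $i$ such that $H(y_i\mid Q,y_{<i})$ and $H(y_i\mid Q',y_{<i})$ are both at least $\log2-\eps^2$. Pinsker's inequality then gives
\begin{equation}\label{e-pinsker}
|\mathbb P(U,\,y_i=0)-\mathbb P(U,\,y_i=1)|\le2\eps
\end{equation}
for every event $U$ determined by $(Q,y_{<i})$, and for every event determined by $(Q',y_{<i})$.

\emph{Step 3.} Draw an arrow from each pair with $y_i=0$ to all pairs with $y_i=1$ and the same $(Q,y_{<i})$. Draw an arrow from each pair with $y_i=1$ to all pairs with $y_i=0$ and the same $(Q',y_{<i})$. Along a directed path, $y$ alternates between the two halves $Y_0,Y_1$ of one node of the tree. Fix $\tau\in Y_0-Y_1$. Two consecutive arrows move $x\in X$ by $\tau$, with an error of at most $|\tau|/2$. As in Lemma \ref{lem-tree}, directed paths therefore have length at most some $J'=J'(L)$.

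Let $d$ be the greatest length of a directed path starting at a given pair. Let $U$ be the event that $(Q,y_{<i})$ is shared with some pair having $y_i=0$ and $d\le j$. Then \eqref{e-pinsker} yields
\[
\mathbb P(y_i=0,\ d\le j)\le\mathbb P(y_i=1,\ d\le j-1)+2\eps .
\]
The same holds with $0$ and $1$ interchanged. Adding, we get $\mathbb P(d=j)\le4\eps$ for all $j$, so $1\le4(J'+1)\eps$. This is false when $\gamma$ and $\rho$ are small.
\end{proof}

\section{Displacements and a rigidity principle}\label{S-4}

For $f\in\E$ and $M\subseteq\E$, put
\[
D_n(f)=\{\delta(f,v):v\in\V_n\},\qquad N_n(M)=\sup_aN(M_a,\lambda^n)\le C\lambda^{-n}.
\]
The next lemma says that many distinct displacements leave little room for translations.

\begin{lem}\label{lem-ineq}
Let $M,M'\subseteq\E$, let $n,s\ge1$ be integers, and let $W\ge1$. Suppose that for every $f\in M$ we have $f\cdot v\in M'$ for all $v\in\V_n$, and that $D_n(f)$ has a $\lambda^{n+s}$-separated subset with at least $W$ points. Then
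\[
N_{n+s}(M)\le Cn^C\,W^{-c_1}N_n(M)\,N_s(M').
\]
\end{lem}
\begin{proof}
Fix $a$. By Lemma \ref{lem-basic}(iii), we can split $M_a$ into at most $CN_n(M)$ non-empty sets $B$ on each of which $u(f,v)$, and hence $\delta(f,v)$, is independent of $f$ for all $v\in\V_n$. Fix $B$. The words $v$ and $u(f,v)$ have length at most $Cn$, so the pair $(\beta_v,\alpha_{u(f,v)})$ takes at most $Cn^C$ values. Thus there is a $\lambda^{n+s}$-separated set $A$ of at least $W/(Cn^C)$ displacements which come from one such pair $(\beta',\alpha')$. By \eqref{e-coord},
\[
(A+B)/\alpha'\subseteq M'_{a\beta'/\alpha'}\subseteq E .
\]
Apply Proposition \ref{pro-sum} at the scale $\lambda^{n+s}/|\alpha'|$, which is comparable to $\lambda^s$. We obtain $|A|^{c_1}N(B,\lambda^{n+s})\le CN_s(M')$. Now sum over $B$.
\end{proof}

\begin{pro}\label{pro-growth}
Let $M\subseteq\E$ be non-empty, closed and invariant. There are no $\eps>0$ and $n_0$ such that $|D_n(f)|\ge e^{\eps n}$ for all $f\in M$ and $n\ge n_0$.
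\end{pro}
\begin{proof}
Suppose there are, and let $h=\liminf_n n^{-1}\log N_n(M)\in[0,\infty)$. Fix $n\ge n_0$ such that
\[
Cn^Ce^{-c_1\eps n}N_n(M)\le e^{(h-c_1\eps/2)n},
\]
with $C$ as in Lemma \ref{lem-ineq}. The functions $\delta(\cdot,v)$ are continuous and $M$ is compact. So there is $s_0$ such that every $D_n(f)$, $f\in M$, contains at least $e^{\eps n}$ points which are $\lambda^{n+s_0}$-separated. Lemma \ref{lem-ineq} gives $N_{n+s}(M)\le e^{(h-c_1\eps/2)n}N_s(M)$ for all $s\ge s_0$. Iterating, we get $h\le h-c_1\eps/2$, a contradiction.
\end{proof}

We shall use this proposition mainly in the following form.

\begin{pro}\label{pro-rigid}
Let $M$ be minimal, and let $\mathbb K$ be a field which is complete for an absolute value. Suppose that invertible affine maps $A_{f,v}$ of $\mathbb K^r$ are given for all $f\in M$ and all words $v$, such that:
\begin{itemize}
\item[(a)] $A_{f,vv'}=A_{f,v}\circ A_{f\cdot v,v'}$, and $A_{f,v}$ is locally constant in $f$;
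\item[(b)] the linear part of $A_{f,v}$ has norm at most $C\theta^{|v|}$, for some $\theta<1$;
\item[(c)] for each $f$ there is a linear form $\ell\ne0$ such that $\ell(A_{f,v}(0))$ depends on $v$ only through $\delta(f,v)$.
\end{itemize}
For an infinite word $\mathbf x$ put $z(f,\mathbf x)=\lim_nA_{f,x_1\ldots x_n}(0)$. Then for every $f\in M$, the set $Z_f$ of all points $z(f,\mathbf x)$ lies in an affine hyperplane.
\end{pro}
\begin{proof}
Only finitely many maps $A_{f,j}$ occur for letters $j$. So (a) and (b) give
\begin{equation}\label{e-tail}
\|A_{f,vv'}(0)-A_{f,v}(0)\|\le C\theta^{|v|}.
\end{equation}
Hence $z$ is well defined and continuous. Also $A_{f,v}(Z_{f\cdot v})\subseteq Z_f$. It follows that the set of $f$ for which the conclusion holds is closed and invariant. By minimality it suffices to show that this set is not empty.

Suppose it is empty. By compactness, every $Z_g$ with $g\in M$ contains points $z_0,\dots,z_r$ with $|\det(z_1-z_0,\dots,z_r-z_0)|\ge c$. By Cramer's rule, every linear form $\ell'\neq0$ takes two values on $Z_g$ which differ by at least $c\|\ell'\|$. By \eqref{e-tail}, there is then $k$, independent of $g$ and $\ell'$, with the following property: there are words $v_1,v_2$ of length $k$ such that
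\[
\ell'(A_{g,v_1v_1'}(0))\ne\ell'(A_{g,v_2v_2'}(0))\quad\text{for all words }v_1',v_2'.
\]

Fix $f\in M$ and its form $\ell$. Given a word $v$, apply this with $g=f\cdot v$ and with $\ell'$ equal to $\ell$ composed with the linear part of $A_{f,v}$. Starting from the empty word and repeating, we obtain $2^p$ words of length $pk$ such that continuations of different ones always give different values of $\ell(A_{f,\cdot}(0))$. For $p=\lfloor n/k\rfloor$, all these words can be continued into $\V_n$. By (c), $|D_n(f)|\ge2^{\lfloor n/k\rfloor}$. This contradicts Proposition \ref{pro-growth}.
\end{proof}

\section{The slopes of a minimal set}\label{S-5}

This section is devoted to the following result.

\begin{pro}\label{pro-slopes}
The maps in a minimal set have only finitely many slopes.
\end{pro}

Let $\Gamma$ be the multiplicative group generated by the numbers $|\alpha_i|$ and $|\beta_j|$. We treat algebraic coefficients first. Baker's theorem was brought to the embedding problem in \cite{AHW}.

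\begin{lem}\label{lem-baker}
Suppose that $a_0\ne0$ and all coefficients of $\Phi$ and $\Psi$ are algebraic. Then only finitely many elements of $\pm a_0\Gamma$ are slopes of maps in $\E$.
\end{lem}
\begin{proof}
Fix a basis $\gamma_1,\dots,\gamma_q$ of $\Gamma$. If $a_f=\pm a_0\gamma_1^{m_1}\cdots\gamma_q^{m_q}$, put $\bm(f)=(m_1,\dots,m_q)$. There is $C_1$ with $|\bm(f\cdot v)-\bm(f)|\le C_1n$ for $v\in\V_n$ and $n\ge1$. Suppose that $H=|\bm(f_0)|$ is very large for some $f_0\in\E$. The constants below do not depend on $H$. For $1\le n\le\sqrt H$ put
\[
M(n)=\{f\in\E:\ a_f\in\pm a_0\Gamma,\ |\bm(f)-\bm(f_0)|\le H/2-C_1n\}
\]
and $N_n=N_n(M(n))$. Then $1\le N_n\le C\lambda^{-n}$.

Let $f\in M(1)$, $n\le\sqrt H$, and $v,v'\in\V_n$ with $Q:=\psi_v(0)-\psi_{v'}(0)\ne0$. Then $\delta(f,v)-\delta(f,v')=a_fQ-P$, where $P$ and $Q$ lie in a fixed number field and have logarithmic height at most $Cn$. The height of $a_f$ is at least $cH$, so $a_fQ\ne P$. Theorem \ref{thm-baker} and Liouville's inequality give
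\[
|\delta(f,v)-\delta(f,v')|\ge\exp(-Cn\log H).
\]
Apply Lemma \ref{lem-ineq} to $M(n+s)$ and $M(s)$, using \eqref{e-many}. We find constants $n_0,\eps_1,C_2$ such that, with $p=\lceil C_2\log H\rceil$,
\[
N_{n+s}\le e^{-2\eps_1n}N_nN_s\qquad(n\ge n_0,\ s\ge pn,\ n+s\le\sqrt H).
\]
Hence $N_{p^2n}\le(e^{-2\eps_1n}N_n)^{p^2-p}N_{pn}$. For large $H$ this implies
\[
\frac{\log N_{p^2n}}{p^2n}\le\frac{\log N_n}{n}-\eps_1\qquad(n\ge n_0,\ p^2n\le\sqrt H).
\]
We can apply this to $n=n_0,\,p^2n_0,\,p^4n_0,\dots$, and the number of steps tends to infinity with $H$. But $0\le n^{-1}\log N_n\le C$. So $H$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-slopes}]
Let $M$ be minimal. Let $R\subset\R$ be the $\Q$-algebra generated by the coefficients of $\Phi$ and $\Psi$ and the inverses of their ratios. Call a ring homomorphism $\sigma:R\to\R$ \emph{admissible} if its values are algebraic and it moves the coefficients so little that the following hold: the ratios keep their signs, the resulting families $\Phi^\sigma,\Psi^\sigma$ are IFSs, their attractors $E^\sigma,F^\sigma$ are not singletons, and $\Phi^\sigma$ is strongly separated.

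The relations among the generators of $R$ form a finitely generated ideal. By Theorem \ref{thm-tarski}, admissible homomorphisms exist, and any given $\gamma\in\Gamma\setminus\{1\}$ satisfies $\sigma(\gamma)\ne1$ for one of them. Each $\sigma(\Gamma)$ is torsion-free. By induction on the rank of the common kernel, finitely many admissible $\sigma$ are jointly injective on $\Gamma$.

Fix an admissible $\sigma$. We show that the embeddings in $M$ survive the specialization. Apply Proposition \ref{pro-rigid} in $\R^2$ to
\[
A_{f,v}(x,y)=\big(\psi_v^\sigma(x),\ \phi^\sigma_{u(f,v)}(y)\big).
\]
Conditions (a) and (b) follow from Lemma \ref{lem-basic}. For (c), consider the pairs $(Q,P)\in R^2$ with $P=a_fQ$. Any two of them satisfy $PQ'=P'Q$. So their images under $\sigma$ are annihilated by one linear form $\ell\ne0$. If $\delta(f,v)=\delta(f,v')$, then $A_{f,v}(0)-A_{f,v'}(0)$ is such an image. This proves (c).

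Thus $Z_f$ lies on a line. Its first coordinates fill $F^\sigma$. Its second coordinates lie in $E^\sigma$, and they meet two of the sets $\phi_i^\sigma(E^\sigma)$ because $f$ is reduced. So the line is the graph of a reduced embedding $f^\sigma$ of $F^\sigma$ into $E^\sigma$, which depends continuously on $f$. The inclusion $A_{f,v}(Z_{f\cdot v})\subseteq Z_f$ shows that
\[
u(f^\sigma,v)=u(f,v),\qquad f^\sigma\cdot v=(f\cdot v)^\sigma .
\]
Hence $M^\sigma=\{f^\sigma:f\in M\}$ is a minimal set for $(\Phi^\sigma,\Psi^\sigma)$.

If the slope of $f^\sigma$ is transcendental, then $\delta(f^\sigma,v)$ determines $\psi_v^\sigma(0)$. By \eqref{e-many} and Proposition \ref{pro-growth} for the specialized systems, this cannot hold for all $f\in M$. So some $f^\sigma$ has algebraic slope. Its orbit has finitely many slopes by Lemma \ref{lem-baker}, and it is dense in $M^\sigma$. Hence $M^\sigma$ has finitely many slopes.

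Now fix any $f\in M$. By \eqref{e-coord}, $\sigma(\beta_v/\alpha_{u(f,v)})$ takes finitely many values as $v$ varies, for each admissible $\sigma$. By joint injectivity, so does $\beta_v/\alpha_{u(f,v)}$. Thus the dense orbit of $f$ has finitely many slopes, and so does $M$.
\end{proof}

\section{The proof of Theorem \ref{thm-nonlattice}}\label{S-6}

In this section $\log|\beta_j|/\log|\beta_{j'}|$ is irrational for some $j,j'$. The only consequence we need is:
\begin{equation}\label{e-dense}
\text{if $r_n\downarrow0$ and $s>0$, there are words $v_n$ with $r_n/|\beta_{v_n}|\to s$.}
\end{equation}
The argument is modelled on Furstenberg's treatment of non-lacunary semigroups \cite{Fur67}. The use of Orponen's theorem follows \cite{AHW}.

\begin{lem}\label{lem-finite}
Every minimal set is finite.
\end{lem}
\begin{proof}
Let $M$ be minimal. Put $P_a=M_a/a$ and $P=\bigcup_a(P_a\cup-P_a)$. By Proposition \ref{pro-slopes}, $P$ is compact and is a finite union of similar copies of subsets of $E$. So its Assouad dimension satisfies $\dim_AP\le\dim_AE<1$.

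Call $B\subseteq[0,1]$ a \emph{tangent} if, for some $a$, it is a Hausdorff limit of sets $(B_n-y_n)/r_n$ with $B_n\subseteq P_a\cap[y_n,y_n+r_n]$ and $r_n\to0$. We claim that there is $s_0>0$ such that
\begin{equation}\label{e-claim}
\text{$P$ contains a translate of $sB$ for every tangent $B$ and all $0<s\le s_0$.}
\end{equation}
Indeed, take $v_n$ as in \eqref{e-dense}. If $s_0$ is small and $n$ is large, Lemma \ref{lem-basic}(iii) shows that $\eta(f,v_n)$ has the same value $\eta_n$ for all $f$ corresponding to points of $B_n$. By \eqref{e-coord}, $(B_n+\eta_n)/|\beta_{v_n}|\subseteq P$. Passing to a limit proves the claim.

Suppose that $M$ is infinite. Then some $P_a$ has an accumulation point, so $\{0,1\}$ is a tangent. By \eqref{e-claim}, $P-P$ contains an interval. Hence some $P_a$ has upper box dimension at least $1/2$.

We next find a tangent of positive Hausdorff dimension, by a standard argument going back to \cite{Fur08}. Given $n$, take a very small dyadic number $\rho$ with $N(P_a,\rho)\ge\rho^{-1/3}$. Among the dyadic intervals $I$ with $\rho\le|I|\le2^{-n}$, choose one maximizing $N(P_a\cap I,\rho)|I|^{-1/4}$. The maximum is at least a constant, depending on $n$, times $\rho^{-1/3}$. It is at most $(|I|/\rho)^{3/4}\rho^{-1/4}$. So $|I|/\rho\ge n$ if $\rho$ is small enough. Pick one point of $P_a$ in each dyadic $\rho$-interval of $I$ that meets $P_a$, and rescale $I$ to $[0,1)$. The uniform measure on the resulting points gives mass at most $|I'|^{1/4}$ to each dyadic interval $I'$ of length at least $1/n$. Letting $n\to\infty$, we obtain a tangent $B$ with $\dim_HB\ge1/4$.

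By \eqref{e-claim}, the set $G=\{(s,y):0<s\le s_0,\ y+sB\subseteq P\}$ projects onto an interval. So $\dim_AG\ge1$. By Theorem \ref{thm-orponen}, there is $x\in B$ such that $\{sx+y:(s,y)\in G\}$ has Assouad dimension $1$. This set lies in $P$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nonlattice}]
It suffices to show that $\E$ is finite, for then $S=\E$ is the required transducer. The set of accumulation points of $\E$ is closed. It is invariant, because the maps $f\mapsto f\cdot v$ are continuous and locally injective. If it is not empty, it contains a minimal set $M$, which is finite by Lemma \ref{lem-finite}.

Take $f\in M$ and $f_n\in\E\setminus\{f\}$ with $f_n\to f$. Let $r_n=\sup_F|f_n-f|$. Passing to a subsequence, we may assume that the supremum is always attained at the same extreme point $x$ of $F$. For small $s>0$, choose words $v_n$ with $r_n/|\beta_{v_n}|\to s$ and $\psi_{v_n}(0)\to x$. To do so, begin with a prefix of an address of $x$ whose ratio is comparable to $\sqrt{r_n}$, and continue it using \eqref{e-dense}.

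By Lemma \ref{lem-basic}(iii), $u(f_n,v_n)=u(f,v_n)=:u_n$ for large $n$. So the points $b_{f_n\cdot v_n}$ and $b_{f\cdot v_n}$ of $E$ are at distance
\[
\frac{|f_n(\psi_{v_n}(0))-f(\psi_{v_n}(0))|}{|\alpha_{u_n}|}=(s+o(1))\Big|\frac{a_{f\cdot v_n}}{a_f}\Big| .
\]
Hence for every small $s>0$ there is $g\in M$ such that $E$ contains one of the points $b_g\pm sa_g/a_f$. This is impossible, as $M$ is finite and $E$ has Lebesgue measure zero. So the compact set $\E$ has no accumulation point.
\end{proof}

\section{The proof of Theorem \ref{thm-main}}\label{S-7}

By Lemma \ref{lem-easy} and Theorem \ref{thm-nonlattice}, it remains to construct a transducer when $F$ embeds in $E$ and all $|\beta_j|$ are integer powers of one number $\beta\in(0,1)$. Fix a minimal set $M$ and put $Tf=f\cdot w$. For $f\in M$ and $v\in\V_n$, define the \emph{carry}
\[
\kappa(f,n,v)=\lambda^{-n}\big(\eta(f,v)-\eta(f,w^n)\big).
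\]
It records the position of $f\cdot v$ relative to $T^nf$. Let $\K$ be the set of all carries. Let $\Omega$ be the finite set of numbers $\lambda^{-n}\beta_v$ with $n\ge0$ and $v\in\V_n$. The key statement is the following.

\begin{pro}\label{pro-carry}
There are $f\in M$ and a finite set $\K_0$ such that, for infinitely many $n$, we have $\kappa(f,n,v)\in\K_0$ for all $v\in\V_n$.
\end{pro}

We first explain how it finishes the proof.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $f$ as in the proposition. Since $M$ has finitely many slopes, there are $n<n'$ for which the set
\[
\big\{\big(a_{f\cdot v},\ \lambda^{-t}\beta_v,\ \kappa(f,t,v)\big):\ v\in\V_t\big\}
\]
is the same at $t=n$ and at $t=n'$. For $y\in\R$ put $y_t=\lambda^{-t}(y+\eta(f,w^t))$, and choose $y$ so that $y_n=y_{n'}$. Let $g(x)=a_f(x+y)$ and $g_v=\phi_{u(f,v)}^{-1}\,g\,\psi_v$. For $v\in\V_t$ we have
\[
g_v(x)=a_{f\cdot v}\Big(x+\frac{y_t+\kappa(f,t,v)}{\lambda^{-t}\beta_v}\Big).
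\]
Therefore $\{g_v:v\in\V_n\}=\{g_v:v\in\V_{n'}\}$.

Let $S=\{g_v:|\beta_v|>\lambda^{n'+1}\}$, a finite set. By what we have just shown, every member of $S$ can be written as $g_v$ with $|\beta_v|>\lambda^{n'}$. For such $v$ and any letter $j$, we have $g_{vj}\in S$, and $g_v\psi_j=\phi_{u(f\cdot v,j)}\,g_{vj}$ by Lemma \ref{lem-basic}(ii). So $S$ is a transducer.
\end{proof}

\subsection{The arithmetic of carries}

We bound the carries in every absolute value, much as in the theory of numeration in Pisot bases \cite{Fro}. By Proposition \ref{pro-slopes}, $\eta(f,j)$ is locally constant on $M$, so it takes finitely many values. Let $V\subset\R$ be the span of these values and $1$ over $\Bbbk=\Q(\beta)$. Choose a basis in which they have coordinates in $\Z[\beta]$, and identify $V$ with $\Bbbk^r\subset\R^r$. By \eqref{e-cocycle}, $\K\subset V$. For an absolute value $\pl$ on $\Bbbk$, let $|\kappa|_\pl$ be the largest absolute value of a coordinate of $\kappa$.

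Suppose that $|\beta|_\pl<1$. For each coordinate $\eta_i$ of $\eta$, apply Proposition \ref{pro-rigid} to the maps $A_{f,v}(y)=\beta_vy+\eta_i(f,v)$ of the completion $\Bbbk_\pl$. Its hypotheses follow from \eqref{e-cocycle}, and a hyperplane is now a point. We obtain a bounded map $z_\pl:M\to\Bbbk_\pl^r$ with
\begin{equation}\label{e-z}
z_\pl(f)=\eta(f,v)+\beta_v\,z_\pl(f\cdot v)\quad\text{for all }v.
\end{equation}
Consequently
\begin{equation}\label{e-kz}
\kappa(f,n,v)=z_\pl(T^nf)-\lambda^{-n}\beta_v\,z_\pl(f\cdot v),
\end{equation}
and $\K$ is bounded for $\pl$.

If $\beta$ is algebraic, let $\|\kappa\|$ be the maximum of $|\kappa|_\pl$ over the archimedean places with $|\beta|_\pl=1$. We call it the \emph{size} of $\kappa$. If there is no such place, the size is $0$.

\begin{lem}\label{lem-arith}
If $\beta$ is transcendental, then $\K$ is finite. If $\beta$ is algebraic, then $\K$ is bounded in $\R^r$, and for $R\ge2$ the carries of size at most $R$ are $R^{-C}$-separated in $\R^r$.
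\end{lem}
\begin{proof}
By \eqref{e-cocycle}, a carry is a difference of two sums $\sum_m\pm\beta^m\eta_m$. In each sum the exponents $m$ are distinct integers bounded above by a constant, and the $\eta_m$ are values of $\eta(f,j)$.

If $\beta$ is transcendental, the coordinates of a carry are therefore Laurent polynomials in $\beta$ with bounded integer coefficients and degree bounded above. Boundedness for the $\beta$-adic absolute value bounds the order from below. So $\K$ is finite.

Let $\beta$ be algebraic. The places with $|\beta|_\pl<1$, including the given real one, were treated above. If $|\beta|_\pl>1$, then $\K$ is bounded for $\pl$ by summing a geometric series. If $\pl$ is non-archimedean and $|\beta|_\pl=1$, then $|\kappa|_\pl\le1$ on $\K$. Only finitely many places have $|\beta|_\pl\ne1$. Now apply the product formula to a non-zero coordinate of the difference of two carries.
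\end{proof}

This proves Proposition \ref{pro-carry} unless $\beta$ is algebraic with a conjugate on the unit circle.

\subsection{Conjugates on the unit circle}

Assume now that $\beta$ has such a conjugate. We show that large carries are rare.

The \emph{$m$-itinerary} of $f\in M$ is the sequence of symbols $(a_{T^if},\eta(T^if,w))$, $0\le i<m$. The symbol is locally constant, and $b_f/a_f=-\sum_{i\ge0}\lambda^i\eta(T^if,w)$ by \eqref{e-coord}. So $(M,T)$ is a subshift. Let $h$ be its topological entropy.

Let $z:M\to\R^r$ be the map \eqref{e-z} for the given real place. Maps with the same $m$-itinerary satisfy $|z(f)-z(f')|\le C\lambda^m$. Also, $-b_f/a_f$ is the image of $z(f)$ under the linear form on $\R^r$ which extends the inclusion $V\subset\R$. Together with Lemma \ref{lem-basic}(iii), these facts give the following.
\begin{itemize}
\item[(A)] For each slope $a$, the set $X_a=\{z(f):f\in M,\ a_f=a\}$ is bi-Lipschitz equivalent to $M_a$. So it is $L'$-disconnected for some $L'$.
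\item[(B)] The maps $f$ with $z(f)$ in a given cube of side $\lambda^m$ have at most $C$ different $m$-itineraries.
\item[(C)] The set $X'=\bigcup_{\omega\in\Omega}\omega z(M)$ contains each $X_a$, and $N(X',\lambda^m)\le e^{(h+o(1))m}$.
\end{itemize}

A \emph{triple} will mean $(g,g',\omega)=(T^nf,\,f\cdot v,\,\lambda^{-n}\beta_v)$ with $f\in M$ and $v\in\V_n$. By \eqref{e-kz}, its carry is $z(g)-\omega z(g')$. Since $\V_nw\subseteq\V_{n+1}$, each $(T^ig,T^ig',\omega)$ is again a triple. Their carries $\kappa_i$ satisfy
\begin{equation}\label{e-rec}
\kappa_{i+1}=\lambda^{-1}(\kappa_i+\tau_i),\qquad \tau_i=\omega\,\eta(T^ig',w)-\eta(T^ig,w).
\end{equation}
The $\tau_i$ lie in a finite set. Let $U_R$ be the set of $g$ which occur as the first entry of a triple whose carry has size in $[R,2R)$.

\begin{lem}\label{lem-rare}
There are $\theta,\eps>0$ such that, for all large $R$, the elements of $U_R$ have at most $e^{(h-2\eps)t}$ different $t$-itineraries, for some integer $t=t(R)\ge R^\theta$.
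\end{lem}
\begin{proof}
By \eqref{e-rec}, the size of $\kappa_i$ changes by at most $C$ at each step. If $\kappa_{i+p}=\kappa_i$, then
\[
(\lambda^p-1)\kappa_i=\tau_i+\lambda\tau_{i+1}+\dots+\lambda^{p-1}\tau_{i+p-1}.
\]
As $\lambda$ is not a root of unity, Theorem \ref{thm-baker} gives $\|\kappa_i\|\le(2p)^C$. Hence there is $\theta\in(0,1/2)$ with the following property. If $R$ is large and $\|\kappa_0\|\in[R,2R)$, then the carries $\kappa_i$ with $i\le2R^\theta$ are distinct and have size at most $3R$.

By Lemma \ref{lem-arith}, we can take $m=\lceil C_3\log R\rceil$, with $C_3$ constant, so that the carries of size at most $3R$ are $\lambda^m$-separated. There are at most $R^C$ of them. Call such a carry $\kappa$ \emph{popular} if
\[
N\big(X_a\cap(X'+\kappa),\lambda^m\big)\ge\lambda^{\gamma m}N(X',\lambda^m)\quad\text{for some slope }a.
\]
By (A) and Proposition \ref{pro-diff}, we can fix $\gamma>0$ so that at most $R^{\theta/2}$ carries are popular, for all large $R$. Put $\eps=\frac14\gamma\log(1/\lambda)$ and $t=m\lceil R^\theta/m\rceil$.

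For a triple with $\|\kappa_0\|\in[R,2R)$, make a record as follows. Write down $\kappa_0$ and $\omega$. Then, in stages $i=0,\dots,t/m-1$, write down the $m$-itineraries of $T^{im}g$ and $T^{im}g'$. By \eqref{e-rec}, the record before stage $i$ determines $\kappa_{im}$. The point $z(T^{im}g)$ lies in $X_a\cap(X'+\kappa_{im})$ for some $a$, and it determines $z(T^{im}g')$. By (B), the number of possibilities at stage $i$ is at most
\[
C\sum_aN\big(X_a\cap(X'+\kappa_{im}),\lambda^m\big).
\]
By (C), for large $R$ this is at most $e^{(h+1)m}$. It is at most $e^{(h-3\eps)m}$ if $\kappa_{im}$ is not popular. Since the $\kappa_{im}$ are distinct, each record has at most $R^{\theta/2}$ popular stages.

In a finite rooted tree, the number of leaves is at most the largest product of branching numbers along a path from the root. So the number of records is at most
\[
R^C\,e^{(h-3\eps)t}\,e^{(1+3\eps)mR^{\theta/2}}\le e^{(h-2\eps)t}
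\]
for large $R$. The record determines the $t$-itinerary of $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-carry}]
Only the case of this subsection is left. Let $\mu$ be an ergodic $T$-invariant measure on $M$ with entropy $h$. Let $R$ run through large powers of $2$, and let $U_R^*$ be the union of the cylinders of length $t=t(R)$ which meet $U_R$. By Lemma \ref{lem-rare}, those of these cylinders which have measure at most $e^{-(h-\eps)t}$ have total measure at most $e^{-\eps t}$. This is summable over $R$.

By the Borel--Cantelli lemma and the Shannon--McMillan--Breiman theorem, $\mu$-almost every point lies in only finitely many $U_R^*$. So $\mu(\bigcup_{R\ge R_0}U_R^*)<1$ for some power $R_0$ of $2$. By Poincar\'e recurrence, there is $f\in M$ such that $T^nf$ avoids this union for infinitely many $n$. For these $n$, all the carries $\kappa(f,n,v)$ have size less than $R_0$. By Lemma \ref{lem-arith}, they lie in a fixed finite set.
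\end{proof}

\section{Applications and remarks}\label{S-8}

\begin{proof}[Proof of Corollary \ref{cor-arith}]
Let $S$ be a transducer and $g\in S$. Let $G$ and $H$ be the groups generated by $\Phi$ and $\Psi$. By \eqref{e-trans}, right multiplication by $\psi_j$ maps the finite set of cosets $\{Gg':g'\in S\}$ into itself. It is injective, so $H$ permutes this set. The kernel $H_0$ of the action is normal of finite index, and $gH_0g^{-1}\subseteq G$. This proves (ii).

Since $F$ is not a singleton, $H$ contains a non-trivial translation, namely a commutator of two generators. Hence so does $H_0$. Thus $gH_0g^{-1}$ contains the translation by some $t\ne0$ and, by normality, the translation by $\beta_jt$. Both lie in $G$, so $\beta_j\in K$. A positive power of $g\psi_jg^{-1}$ lies in $G$, so its fixed point is in $K$. This proves (i).

When the transducer reads $jjj\ldots$, some state $g'$ repeats. Then $g'\psi_j^n=\phi_ug'$ with $n\ge1$. So $\beta_j^n=\alpha_u$, which gives (iii).
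\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dec}]
We run two procedures in parallel. The first lists all finite transition tables. For each, it tests whether \eqref{e-trans} has a solution with non-zero slopes, which is possible by Theorem \ref{thm-tarski}. By Theorem \ref{thm-main}, it halts exactly when $F$ embeds in $E$.

For the second, take a compact interval $I$ with rational endpoints which is mapped into itself by all the maps of $\Phi$ and $\Psi$. Put $E_n=\bigcup_{|u|=n}\phi_u(I)$. The sets $\phi_i(E_n)$ are disjoint for large $n$, so we can compute a rational $a_*$ with $0<a_*\le\Delta/\diam F$. For $n=1,2,\dots$, test whether there are $a,b$ with $|a|\ge a_*$ and $a\psi_v(0)+b\in E_n$ for all $|v|\le n$. Halt if there are none. The solution sets are compact and decreasing. Their intersection consists of embeddings and contains $\E$. So this procedure halts exactly when $F$ does not embed in $E$.
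\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-central}]
Note first that a non-zero polynomial with coefficients in $\{0,\pm1\}$ has no root in $(0,1/2)$.

Suppose that $F\subseteq\C_\alpha$ and $|\beta_j|=\alpha^{q/p}$. Take a transducer $S$ and fix its transitions, so that every word induces a self-map of $S$. By \eqref{e-many} and the pigeonhole principle, there are words $v,v'$ which induce the same self-map and satisfy $\beta_v=\beta_{v'}$ and $t:=\psi_v(0)-\psi_{v'}(0)\ne0$. Fix $g\in S$. For each $i\ge0$ we have
\[
g\psi_j^i\psi_v=\phi_ug',\qquad g\psi_j^i\psi_{v'}=\phi_{u'}g'
\]
with the same $g'$. Comparing slopes gives $|u|=|u'|$. Subtracting, we get $a_gt\beta_j^i=\phi_u(0)-\phi_{u'}(0)$. This is the value at $\alpha$ of a non-zero polynomial with coefficients in $\{0,\pm1\}$. For $0\le i<p$, the numbers $iq$ run through all residues modulo $p$. Multiplying these $p$ identities by suitable signs and powers of $\alpha$ gives \eqref{e-poly}.

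The converse uses the construction of \cite[Section 7]{FRW}. Let $m$ exceed the degrees of the $P_i$. Put $\rho=\alpha^{m+1/p}$ and $b=P_0(\alpha)\ne0$, and let $F$ be the attractor of $\{\rho x,\rho x+b\}$. If $n=sp+i$ with $0\le i<p$, then $b\rho^n=\alpha^{nm+s}P_i(\alpha)$. Different $n$ involve disjoint sets of powers of $\alpha$. Let $y$ be the sum of all the powers which occur with coefficient $-1$. Then $y+F\subseteq\C_\alpha$, so $\alpha\in\Lambda_p$.

Finally, \eqref{e-poly} shows that $\alpha$ is a root of $P_1(x)^p-xP_0(x)^p$. The degrees of the two terms are incongruent modulo $p$, and so are their orders at $0$. Hence the extreme coefficients of this polynomial are $\pm1$, and $\alpha$ is a unit. If $\alpha$ lies in no $\Lambda_p$ with $p\ge2$, the exponents are integers by Corollary \ref{cor-arith}(iii).
\end{proof}

\begin{rem}
The sets $\Lambda_p$ are tied to Lehmer's problem. Let $\theta<2$ be a Salem number, choose $p$ with $\theta^{p-1}<2<\theta^p$, and put $\alpha=\theta^{-p}$. There are $2^{pn}$ tuples $(P_0,\dots,P_{p-1})$ of polynomials of degree less than $n$ with coefficients in $\{0,1\}$. Each algebraic integer $P_i(\alpha)-\theta^{-i}P_0(\alpha)$ has one conjugate of modulus $O(\theta^{pn})$, and the others are $O(n)$. So for $1\le i<p$ these numbers jointly take $O(n^C\theta^{p(p-1)n})$ values. For large $n$, two tuples give the same values, and their difference solves \eqref{e-poly}. Thus $\alpha\in\Lambda_p$. Lehmer's number $1.17628\ldots$ gives $0.444\ldots\in\Lambda_5$. A uniform bound on the denominators $p$ would therefore imply that Salem numbers are bounded away from $1$.
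\end{rem}

\begin{rem}
We have not obtained a bound on the number of states of the transducer. When the ratios of $\Psi$ are commensurable, Theorem \ref{thm-main} determines which sets occur in $E$, but not all the positions in which they occur. Our proof does not cover targets $E$ with overlaps, or sets in higher dimensions.
\end{rem}

\appendix
\section{}\label{S-A}

We collect the external results used above. Write $\hgt$ for the absolute logarithmic Weil height. Two standard facts are needed; see \cite{BG}. Liouville's inequality says that $|\xi|\ge e^{-d\,\hgt(\xi)}$ for an algebraic number $\xi\ne0$ of degree at most $d$. If $\gamma_1,\dots,\gamma_q$ are multiplicatively independent algebraic numbers, then $\hgt(\gamma_1^{m_1}\cdots\gamma_q^{m_q})\ge c|\bm|$ for all $\bm\in\Z^q$.

The following is a special case of the theory of linear forms in logarithms.

\begin{thm}[Baker and W\"ustholz \cite{BW}]\label{thm-baker}
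Let $\mathbb L\subset\mathbb C$ be a number field and let $\gamma_1,\dots,\gamma_q\in\mathbb L\setminus\{0\}$. There is $C$ such that for all $\xi\in\mathbb L\setminus\{0\}$ and $\bm\in\Z^q$ with $\xi\gamma_1^{m_1}\cdots\gamma_q^{m_q}\ne1$,
\[
\log|\xi\gamma_1^{m_1}\cdots\gamma_q^{m_q}-1|\ge-C\,(1+\hgt(\xi))\log(2+|\bm|).
\]
\end{thm}

\begin{thm}[Tarski; see \cite{BCR}]\label{thm-tarski}
If a finite system of polynomial equations and inequalities with real algebraic coefficients has a real solution, then it has a real algebraic solution. Whether a finite Boolean combination of such conditions has a real solution is decidable.
\end{thm}

\begin{thm}[Orponen \cite{Orp}]\label{thm-orponen}
Let $G\subset\R^2$. The set of $x\in\R$ for which
\[
\dim_A\{sx+y:(s,y)\in G\}<\min\{1,\dim_AG\}
\]
has Hausdorff dimension zero.
\end{thm}

\end{document}
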